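\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Scal}{{\rm Scal}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\rv}{{\rm v}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fR}{\mathfrak{R}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
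\newtheorem{question}[equation]{Question}

\begin{document}

\title[Codimension 4 under an $L^2$ scalar curvature bound]{Codimension $4$ Regularity under an $L^2$ Bound on Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study noncollapsed manifolds with Ricci curvature bounded below, and their Gromov--Hausdorff limits. We prove that the upper Ricci bound in the codimension $4$ theorem of Cheeger and Naber can be replaced, in every dimension, by an $L^2$ bound on the scalar curvature. The singular set is then $(n-4)$-rectifiable and has finite $(n-4)$-dimensional measure. The exponent $2$ cannot be lowered. We also prove the estimate $\fint_{B_1}|\Rm|^q\le C(1+\fint_{B_2}|\Scal|^q)$ for all $1<q\le2$, which contains the $L^2$ curvature bound of Jiang and Naber. In dimension $4$ this gives a finiteness theorem which answers a question of Jiang and Wei.
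\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g,p)$, $n\ge4$, be a complete pointed Riemannian manifold with
\begin{equation}\label{e:hyp}
\Ric\ge-(n-1),\qquad \Vol(B_1(p))>\rv>0,
\end{equation}
and consider a pointed Gromov--Hausdorff limit of such manifolds,
\begin{equation}\label{e:lim}
(M_j^n,d_j,p_j)\longrightarrow (X,d,p).
\end{equation}
The singular set $\cS\subset X$ consists of the points at which the density $\Theta(x)=\lim_{r\to0}\cH^n(B_r(x))/\omega_nr^n$ is less than $1$. It is the union of the closed sets $\cS_\epsilon=\{\Theta\le1-\epsilon\}$. Our main result is that $\cS$ has codimension $4$ as soon as the scalar curvatures of the $M_j$ are bounded in $L^2$.

Cheeger and Colding \cite{CC2} showed that $\dim\cS\le n-2$, and that $X\setminus\cS_\epsilon$ is a topological manifold for $\epsilon\le\epsilon(n)$. Suppose in addition that $|\Ric|\le n-1$. Then $\cS=\cS_\epsilon$ for some $\epsilon(n)>0$, by \cite{An}. In this case Cheeger and Naber \cite{CN} proved that $\dim\cS\le n-4$ and that $\Rm$ is bounded in $L^q$ for $q<2$. Jiang and Naber \cite{JN} reached the endpoint: $\cS$ is rectifiable with locally finite $\cH^{n-4}$-measure, and $\Rm$ is bounded in $L^2$. Cheeger, Jiang and Naber \cite{CJN} gave a second proof of the statements about $\cS$.

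Less is known when the upper bound holds only in an integral sense. The results of \cite{CCT,Ch} assume an integral bound on the full curvature tensor, or a K\"ahler structure. Huang and Zhang \cite{HZ} extended \cite{JN} to Ricci curvature bounded in $L^q$ with $q>n/2$, under an additional $\epsilon$-regularity hypothesis that includes pointwise derivative estimates. They need no pointwise lower bound, so their theorem and ours do not contain one another. The range $q>n/2$ is the one in which almost Euclidean balls have a definite harmonic radius. It never includes the exponent in the following theorem. We write $T_r$ for the $r$-neighborhood of a set.

\begin{theorem}\label{t:main}
Let $X$ be a limit \eqref{e:lim} of manifolds satisfying \eqref{e:hyp} and
\[
\fint_{B_2(p_j)}|\Scal|^2\le\Lambda .
\]
Then $\cS\cap B_1(p)$ is $(n-4)$-rectifiable, and
\[
\cH^{n-4}(\cS\cap B_1(p))\le C(n,\rv)(1+\Lambda).
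\]
At $\cH^{n-4}$-almost every point of $\cS\cap B_1(p)$, every tangent cone has the form $\dR^{n-4}\times(\dR^4/\Gamma)$. Moreover, for $\epsilon>0$ and $r\le1/4$,
\[
\cH^n\big(T_r(\cS_\epsilon\cap B_1(p))\big)\le C(n,\rv,\epsilon)(1+\Lambda)\,r^4 .
\]
\end{theorem}

The exponent is optimal. For every $q<2$, Example \ref{ex} gives a limit with $\dim\cS>n-4$, although the $M_j$ have nonnegative sectional curvature and $\Rm$ bounded in $L^q$. Smaller exponents do still improve on codimension $2$.

\begin{theorem}\label{t:q}
Let $1<q<2$, and replace the integral hypothesis of Theorem \ref{t:main} by $\fint_{B_2(p_j)}|\Scal|^q\le\Lambda$. Then $\cH^{n-2q}(\cS\cap B_1(p))=0$, and for $r\le1/4$,
\[
\cH^n\big(T_r(\cS_\epsilon\cap B_1(p))\big)\le C(n,\rv,q,\epsilon)(1+\Lambda)\,r^{2q}.
\]
\end{theorem}

On smooth manifolds we obtain a nonlinear Calder\'on--Zygmund inequality.

\begin{theorem}\label{t:curv}
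If $M^n$ satisfies \eqref{e:hyp} and $1<q\le2$, then
\[
\fint_{B_1(p)}|\Rm|^q\le C(n,\rv,q)\Big(1+\fint_{B_2(p)}|\Scal|^q\Big).
\]
\end{theorem}

\begin{remark}
For $|\Ric|\le n-1$, Theorems \ref{t:main} and \ref{t:curv} give the codimension $4$ theorem of \cite{CN}, in both its Hausdorff and Minkowski forms, and the $L^2$ estimate of \cite{JN}. Rescaled Eguchi--Hanson metrics, multiplied by $\dR^{n-4}$, show that Theorem \ref{t:curv} fails for $q>2$. We have not been able to treat $q=1$; see Section \ref{s:open}.
\end{remark}

Jiang and Wei \cite{JW} proved the next statement for K\"ahler surfaces and asked whether it holds in general. It extends the finiteness theorem of \cite{CN}.

\begin{corollary}\label{c:four}
The closed $4$-manifolds with $\Ric\ge-3$, $\Vol(M)\ge\rv$, ${\rm diam}(M)\le D$ and $\int_M|\Scal|^2\le\Lambda$ have at most $C(\rv,D,\Lambda)$ diffeomorphism types.
\end{corollary}

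\subsection{Outline of the proof}
Section \ref{s:back} states the results that we quote and gives the example.

In Section \ref{s:cz} we show that on an almost Euclidean ball the $L^q$ norm of $\Ric$ controls that of $\Rm$, for every $q>1$. Harmonic coordinates exist on such a ball, but the metric may degenerate in them. We therefore use a quantity $\cQ\ge c|\Rm|$ which is unchanged by linear changes of coordinates. The transformation theorem of \cite{CJN} lets us renormalize the coordinates on each smaller ball, and there we estimate the mean oscillation of $\cQ$. The Fefferman--Stein inequality then gives the $L^q$ bound. This use of the sharp maximal function comes from the theory of equations with coefficients of small mean oscillation; see \cite{Iw,CP,Kr}.

In Section \ref{s:eps} we exclude singularities of codimension $2$ and $3$ when $\Ric\to0$ in $L^q$. For codimension $2$ we follow the blow-up argument of \cite{CN}, on a slice that avoids the set where $\Ric$ concentrates.

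These results and \cite{CJN} suffice for $q<2$. The curvature bound for $q=2$ needs a sum over all scales, which is carried out in Section \ref{s:neck}. We bound $\Rm$ linearly in terms of $\Ric$ and the failure of $n-3$ functions to have Hessians proportional to $g$. On neck regions, logarithms of heat kernels supply such functions, and the entropy formula makes the errors summable. Summing a monotone quantity against the packing measure of a neck is an idea of \cite{JN}. In Section \ref{s:proofs} we sum over the balls on which $\Ric$ concentrates and prove the theorems.

\section{Background and Preliminaries}\label{s:back}

For a ball $B=B_s(y)$ we write $\lambda B=B_{\lambda s}(y)$ and $\|f\|_{q,B}=(\fint_B|f|^q)^{1/q}$. The ball of radius $s$ about $0\in\dR^n$ is $D_s$. Under \eqref{e:hyp} we have $|\Ric|\le C(n)(1+|\Scal|)$, so from now on we work with $\Ric$. We use freely the basic theory of \cite{CC1,CC2}: volume convergence, the cone and splitting theorems, cutoff functions and the segment inequality.

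\subsection{Stratification and neck regions}
A cone is \emph{$k$-symmetric} if it is isometric to $\dR^k\times C(Z)$. Its \emph{axis} is $\dR^k\times\{o\}$, where $o$ is the vertex of $C(Z)$. A ball $B_r(x)$ is \emph{$(k,\eta)$-symmetric} if it is $\eta r$-Gromov--Hausdorff close to an $r$-ball centered on the axis of such a cone. The image of the axis in $B_r(x)$ is then denoted by $\cL_{x,r}$. The stratum $\cS^k$ consists of the points with no $(k+1)$-symmetric tangent cone. The set $\cS^k_{\eta,r}$ consists of those $x\in B_1(p)$ for which no ball $B_s(x)$, $r\le s<1$, is $(k+1,\eta)$-symmetric.

\begin{theorem}[{\cite[Section 1]{CJN}}]\label{t:strat}
Under \eqref{e:hyp}, $\Vol(\cS^k_{\eta,r})\le C(n,\rv,\eta)r^{n-k}$. In a limit \eqref{e:lim}, $\cS^k$ is $k$-rectifiable, and at $\cH^k$-almost every point of $\cS^k$ every tangent cone is $k$-symmetric.
\end{theorem}

Let $\cC\subset B_{2r}(x_*)$ be a closed set containing $x_*$, with radii $r_x\ge0$ for $x\in\cC$. Put $\tau=10^{-10n}\omega_n$. The set $\cN=B_{2r}(x_*)\setminus\bigcup_{x\in\cC}\overline B_{r_x}(x)$ is a \emph{$(k,\sigma,\eta)$-neck region} if the following hold for $x\in\cC$:
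\begin{enumerate}
\item[(n1)] The balls $B_{\tau^2r_x}(x)\subset B_{2r}(x_*)$ are disjoint.
\item[(n2)] The Bishop--Gromov volume ratios at $x$ of radii $\sigma r_x$ and $r/\sigma$ differ by less than $\sigma^2$.
\item[(n3)] For $r_x\le s\le r/\sigma$, $B_s(x)$ is $(k,\sigma^2)$-symmetric but not $(k+1,\eta)$-symmetric.
\item[(n4)] If $s\ge r_x$ and $B_{2s}(x)\subset B_{2r}(x_*)$, then $\cL_{x,s}\subset T_{\tau s}(\cC)$ and $\cC\cap B_s(x)\subset T_{\tau s}(\cL_{x,s})$.
\item[(n5)] The function $r_x$ is $\sigma$-Lipschitz.
\end{enumerate}
Its packing measure is $\mu=\sum_{r_x>0}r_x^k\delta_x+\cH^k|_{\{r_x=0\}}$. We need the Neck Decomposition and Neck Structure Theorems in the following form.

\begin{theorem}[{\cite[Section 2]{CJN}}]\label{t:neck}
Assume \eqref{e:hyp}, and let $\eta>0$ and $\sigma\le\sigma(n,\rv,\eta)$. Up to a set of volume zero, $B_1(p)$ is covered by sets $\cN_a\cap B_{r_a}(x_a)$ and balls $B_{r_b}(x_b)$, with $r_a,r_b\le1$, such that:
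\begin{enumerate}
\item $\cN_a\subset B_{2r_a}(x_a)$ is a $(k,\sigma,\eta)$-neck region;
\item $B_{2r_b}(x_b)$ is $(k+1,2\eta)$-symmetric;
\item $\sum r_a^k+\sum r_b^k\le C(n,\rv,\sigma,\eta)$.
\end{enumerate}
In each neck region, $C(n)^{-1}s^k\le\mu(B_s(x))\le C(n)s^k$ whenever $x\in\cC$, $s\ge r_x$ and $B_{2s}(x)\subset B_{2r_a}(x_a)$.
\end{theorem}

\subsection{Splitting maps and regular balls}
A harmonic map $u:B_r(x)\to\dR^k$ is \emph{$\epsilon$-splitting} if $|\nabla u|\le1+\epsilon$ and the averages of $|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}|^2$ and $r^2|\nabla^2u^a|^2$ are less than $\epsilon^2$.

\begin{theorem}[Slicing theorem, \cite{CN}]\label{t:slice}
For $\epsilon>0$ there is $\delta(n,\epsilon)>0$ with the following property. Let $\Ric\ge-(n-1)\delta$, and let $u:B_2(p)\to\dR^{n-2}$ be $\delta$-splitting with $u(p)=0$. Then the image of $u$ contains a set $G\subset B_1(0)$ with $|B_1(0)\setminus G|<\epsilon$ such that, for $x\in u^{-1}(G)\cap B_1(p)$ and $r\le1/2$, the map $Au$ is $\epsilon$-splitting on $B_r(x)$ for some $A\in GL(n-2)$.
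\end{theorem}

\begin{definition}
Let $0<\delta\le1/10$. A ball $B_r(x)$ is \emph{$\delta$-regular} if $\Ric\ge-(n-1)\delta^3r^{-2}$ on $M$ and
\[
\Vol(B_s(y))\ge(1-\delta)\omega_ns^n\quad\text{whenever}\quad d(x,y)+s\le r/\delta .
\]
We let $\rho(x)=\rho_\delta(x)\in(0,\infty]$ be the supremum of such $r$.
\end{definition}

The function $\rho$ is $\delta$-Lipschitz, unless it is identically infinite. Suppose $x_j\to x$ in \eqref{e:lim}. By volume convergence and the Bishop--Gromov inequality,
\begin{equation}\label{e:rho}
\liminf\rho(x_j)>0\ \text{ if }\Theta(x)=1,\qquad \rho(x_j)\to0\ \text{ if }\Theta(x)<1-\delta .
\end{equation}
Next we state the Canonical Reifenberg Theorem together with the case $k=n$ of the Geometric Transformation Theorem. Recall that a splitting map to $\dR^n$ is a Gromov--Hausdorff approximation.

\begin{theorem}[{\cite[Section 7]{CJN}}]\label{t:chart}
Given $\epsilon>0$, let $B_1(p)$ be $\delta$-regular with $\delta\le\delta(n,\epsilon)$. There is a harmonic map $u:B_{20}(p)\to\dR^n$, a diffeomorphism onto its image, with the following property. For each $B=B_s(y)$ with $y\in B_3(p)$ and $s\le2$, there is an affine automorphism $A_B$ of $\dR^n$ such that $u_B=A_B\circ u$ satisfies $u_B(y)=0$ and, on $4B$,
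\[
|\nabla u_B|\le C(n),\qquad \fint_{4B}\big|(\langle\nabla u_B^a,\nabla u_B^b\rangle)-I\big|\le\epsilon,\qquad
\big||u_B(z)-u_B(z')|-d(z,z')\big|\le\epsilon s .
\]
\end{theorem}

We call $u_B$ the \emph{chart normalized on $B$}. By invariance of domain, $u_B(B)\supset D_{s/2}$.

\subsection{An example}
\begin{example}\label{ex}
Fix $3/2<q<2$. Write points of $\dR^4$ as $x=(y,z)\in\dR\times\dR^3$. Let $K\subset[0,1]\times\{0\}$ be a self-similar Cantor set of small dimension $a>0$, with natural measure $\nu$, and put $\varrho={\rm dist}(\cdot,K)$. The function
\[
U(x)=|x|^2+\int|x-x'|^{1+a}\,d\nu(x')
\]
is $C^1$, lies in $W^{2,2q}_{\rm loc}$, and satisfies $D^2U\ge c\varrho^{2a-1}I$. Let $\psi$ be the $(1+2a)$-th power of a regularized distance from $K$. Thus $\psi$ is comparable to $\varrho^{1+2a}$, and $|D^2\psi|\le C\varrho^{2a-1}$. The function $V=(|z|^2+\psi^2)^{1/2}$ satisfies $D^2V\ge-|D^2\psi|I$ off $K$. Hence $F=V+C_0U$ is convex for large $C_0$.

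Locally $|D^2V|\le C/V+|D^2\psi|$, and
\[
\int_{\dR^3}V^{-2q}\,dz\le C\,\varrho(y,0)^{-(1+2a)(2q-3)} .
\]
This is locally integrable in $y$ if $(1+2a)(2q-3)<1-a$, which holds for small $a$. So $F\in W^{2,2q}_{\rm loc}$.

The graphs of mollifications $F_j$ of $F$ are noncollapsed and have nonnegative sectional curvature. They satisfy $|\Rm|\le C|D^2F_j|^2$, so $\Rm$ is locally bounded in $L^q$. They converge to the graph of $F$. Near a point of $K$, the function $F$ agrees to first order with $|z|$ plus an affine function. The tangent cone there is therefore not flat. Taking the product with $\dR^{n-4}$, we get $\dim\cS\ge n-4+a$.
\end{example}

\section{Curvature Estimates on Regular Balls}\label{s:cz}

\subsection{A real variable lemma}
It is essential that the constants in the next lemma do not depend on $\theta$.

\begin{lemma}\label{l:real}
For $1<q_0<q$ and $a\ge0$ there are $\eta,C>0$, depending only on $n,q_0,q,a$, with the following property. Assume $\Ric\ge-(n-1)$. Let $\Omega=B_R(p)$ with $R\le2$, and put $\zeta=R-d(p,\cdot)$. Let $r$ be a $\frac1{10}$-Lipschitz function on $\Omega$ with $0<r\le\zeta/10$. Let $f,h\ge0$ be bounded and measurable, and let $0<\theta<1$. Suppose that for $x\in\Omega$ and $s\le r(x)$ there is $c(x,s)\ge0$ with
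\[
\fint_{B_{\theta s}(x)}|f-c(x,s)|\le\eta\|f\|_{q_0,B_s(x)}+\|h\|_{q_0,B_s(x)} .
\]
Put $\bar f(x)=\fint_{B_{\theta r(x)}(x)}f$. If $m$ is measurable and $m(x)\ge\min\{c(x,r(x)),\bar f(x)\}$, then
\[
\int_\Omega f^q\zeta^a\le C\int_\Omega(h^q+m^q)\zeta^a .
\]
\end{lemma}

\begin{proof}
Set
\[
\cM f(x)=\sup_{s\le r(x)}\|f\|_{q_0,B_s(x)},\qquad f^\#(x)=\sup_{s\le\theta r(x)}\inf_c\fint_{B_s(x)}|f-c| .
\]
By hypothesis, $f^\#+\bar f\le m+2\eta\cM f+2\cM h$. The weight $\zeta$ is comparable to $\zeta(x)$ on $B_{r(x)}(x)$, so the maximal theorem shows that $\cM$ is bounded on $L^q(\zeta^a)$.

Use the dyadic cubes of \cite{Chr}, and take the maximal cubes $Q$ whose size is at most a small fixed multiple of $\theta\inf_Qr$. These partition $\Omega$ up to a null set, and the size of $Q$ is comparable to $\theta r$ at each point of $Q$. Every dyadic subcube of $Q$ containing $x$ lies in a ball $B_s(x)$, $s\le\theta r(x)$, of comparable volume. The dyadic Fefferman--Stein inequality \cite{FS} gives
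\[
\int_Qf^q\le C\int_Q(f^\#)^q+C\,\Vol(Q)\Big(\fint_Qf\Big)^q\le C\int_Q(f^\#+\bar f)^q .
\]
Multiplying by $\zeta^a$ and summing, we get $\int f^q\zeta^a\le C\int(m^q+\eta^qf^q+h^q)\zeta^a$. For small $\eta$ the middle term is absorbed.
\end{proof}

\subsection{The metric in normalized charts}
For the rest of this section $B_1(p)$ is $\delta$-regular and $u$ is given by Theorem \ref{t:chart}, with $\epsilon\to0$ as $\delta\to0$. We write $o(1)$ for a quantity which tends to $0$ with $\delta$, all other parameters being fixed. Let $\mathsf d$ be the $GL(n)$-invariant distance on the space of inner products on $\dR^n$.

\begin{lemma}\label{l:JN}
Let $B=B_s(y)$ with $y\in B_1(p)$ and $s\le1$. For each $t<\infty$, in the chart normalized on $B$,
\[
\fint_B|g-I|^t+|g^{-1}-I|^t=o(1).
\]
\end{lemma}

\begin{proof}
This is a John--Nirenberg argument. Consider all balls $B=B_s(y)$ with $d(p,y)+2s\le3$. Through $u$, regard $g$ as a function with values in the inner products on $\dR^n$. Let $g_B$ be the constant inner product that is Euclidean in the chart $u_B$, and put $f_B=\mathsf d(g,g_B)$.

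Fix $B$ and let $h=|g^{-1}-I|$, computed in the chart $u_B$. Then $\fint_{4B}h\le\epsilon$. For $z\in B$ with $h(z)>\sqrt\epsilon$, take the largest $s_z\le s$ with $\fint_{B_{s_z}(z)}h\ge\sqrt\epsilon$. For small $\epsilon$ we have $s_z\le s/10$. By Vitali's lemma, these points are covered by balls $B_i=B_{5s_{z_i}}(z_i)$ of our family, with
\[
\sum\Vol(B_i)\le C\sqrt\epsilon\,\Vol(B),\qquad \fint_{B_i}h\le\sqrt\epsilon .
\]
By Chebyshev's inequality, each $B_i$ contains a point where both $f_B$ and $f_{B_i}$ are at most $C\sqrt\epsilon$. So for some $\gamma=C(n)\sqrt\epsilon$ we have $f_B\le f_{B_i}+\gamma$ on $B_i$, and $f_B\le\gamma$ on $B\setminus\bigcup B_i$.

Let $m_k$ be the supremum of $\Vol(B\cap\{f_B>k\gamma\})/\Vol(B)$ over our family. We have shown that $m_{k+1}\le C\sqrt\epsilon\,m_k\le e^{-1}m_k$. Hence $\fint_B\exp(f_B/2\gamma)\le C$. Since $|g^{\pm1}-I|\le C(e^{f_B}-1)$, the lemma follows.
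\end{proof}

Rescale such a ball $B$ to have radius $1$. Identify $D=D_{1/2}$ with its preimage in $B$ under $u_B$. For a tensor $T$, let $|T|$ be the Euclidean norm of its components, and let $L^b(D)$ refer to this norm and to Lebesgue measure $dx$. The norms $\|T\|_{b,B}$ still refer to $g$. We have $dx\le C\,dv_g$ and $dv_g\le C|g|^{n/2}dx$. Thus Lemma \ref{l:JN} and H\"older's inequality give $g^{\pm1}-I=o(1)$ in $L^t(D)$ and, for $1\le a<b$,
\begin{equation}\label{e:convert}
\begin{gathered}
\|T\|_{L^a(D)}\le C\|T\|_{b,B},\qquad \int_D|T|\,dv_g\le C\|T\|_{L^b(D)},\\
\int_D\big||T|_g-|T|\big|\,dv_g\le o(1)\|T\|_{L^b(D)} .
\end{gathered}
\end{equation}
Here $C$ depends only on $n$, the exponents and the type of $T$, provided $\delta$ is small in terms of these.

\subsection{The Calder\'on--Zygmund estimate}
Let $\partial$ be the flat connection of the coordinates $u$. It is the same for all the charts $u_B$. Hence
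\[
\cQ=|\partial^2g|_g+|\partial g|_g^2
\]
is a well defined continuous function, and $|\Rm|\le C(n)\cQ$.

\begin{lemma}\label{l:osc}
For $q>1$ there is $C_0=C_0(n,q)$ with the following property. Let $0<\theta<1/10$ and $\delta\le\delta(n,q,\theta)$. For each $B=B_s(y)$ with $y\in B_1(p)$ and $s\le1$, there is a constant $c$ with $0\le c\le\min\{\theta s^{-2},C_0\|\cQ\|_{q,B}\}$ and
\[
\fint_{\theta B}|\cQ-c|\le C_0\theta\|\cQ\|_{q,B}+C(n,q,\theta)\|\Ric\|_{q,B}.
\]
\end{lemma}

\begin{proof}
Rescale so that $s=1$, and use the chart $u_B$. Then $\theta B\subset D_{2\theta}$. Put $N=\|\cQ\|_{q,B}$ and fix exponents $1<q_3<q_2<q_1<q$. By \eqref{e:convert},
\[
\|\partial^2g\|_{L^{q_1}(D)}+\|\partial g\|^2_{L^{2q_1}(D)}\le CN .
\]
Fix a smooth radial function $\chi\ge0$, compactly supported in $D$, with $\int\chi\,dx=1$. Put $P=\int\chi\,\partial g$ and $Z=\int\chi\,\partial^2g$, and take $c=|Z|+|P|^2$. Then $c\le CN$. Integration by parts shows that $P$ and $Z$ are $o(1)$, so $c\le\theta$.

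Let $\ell$ be the affine function with $\partial\ell=P$ and $\int\chi(g-\ell)=0$. With $1/t=1/q_2-1/q_1$, the Gagliardo--Nirenberg and Poincar\'e inequalities give
\[
\|\partial g-P\|^2_{L^{2q_2}(D)}\le C\|g-\ell\|_{L^t(D)}\|\partial^2g\|_{L^{q_1}(D)}\le o(1)N .
\]
Consequently
\begin{equation}\label{e:quad}
\|\partial g\otimes\partial g-P\otimes P\|_{L^{q_2}(D)}\le o(1)N .
\end{equation}

Since the coordinates are harmonic,
\begin{equation}\label{e:harm}
g^{kl}\partial_k\partial_lg_{ij}=-2\Ric_{ij}+\mathcal B_{ij}^{\,g}(\partial g,\partial g),
\end{equation}
where the coefficients of the bilinear form $\mathcal B^g$ are polynomials in $g$ and $g^{-1}$. Let $\Delta_0$ be the Euclidean Laplacian. By \eqref{e:quad} and H\"older's inequality,
\[
\Delta_0g=\mathcal B^{I}(P,P)+E,\qquad \|E\|_{L^{q_3}(D)}\le o(1)N+C\|\Ric\|_{q,B}.
\]
Let $w$ be the Newtonian potential of $E1_D$, so that $\|\partial^2w\|_{L^{q_3}(D)}\le C\|E\|_{L^{q_3}(D)}$. As $\Delta_0(g-w)$ is constant, $H=\partial^2(g-w)$ is harmonic in $D$. Since $|\Ric|\le C\cQ$, we have $\|H\|_{L^1(D)}\le CN$. Hence $|H-H(0)|\le C\theta N$ on $D_{2\theta}$. By the mean value property,
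\[
\partial^2g-Z=\big(H-H(0)\big)+\Big(\partial^2w-\int\chi\,\partial^2w\Big).
\]
Combining this with \eqref{e:convert}, \eqref{e:quad} and $\Vol(\theta B)\ge C^{-1}\theta^n$, we obtain
\[
\fint_{\theta B}|\cQ-c|\le C\theta N+C\theta^{-n}\big(o(1)N+\|\Ric\|_{q,B}\big),
\]
with $C=C(n,q)$. Now take $\delta$ small.
\end{proof}

\begin{proposition}\label{p:cz}
Let $q>1$, $\epsilon>0$ and $\delta\le\delta(n,q,\epsilon)$. For every $B=B_s(y)$ with $d(p,y)+s\le1$,
\begin{align}
\|\cQ\|_{q,\frac12B}&\le C(n,q,\epsilon)\|\Ric\|_{q,B}+\epsilon s^{-2},\label{e:cz}\\
\|\cQ\|_{q,\frac12B}&\le C(n,q)\big(\|\Ric\|_{q,B}+\|\cQ\|_{1,B}\big).\label{e:rh}
\end{align}
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:real} with $\Omega=B$, $r=\zeta/10$, $q_0=(1+q)/2$, $f=\cQ$ and $h=C(n,q_0,\theta)|\Ric|$. If $C_0\theta\le\eta$, its hypothesis is Lemma \ref{l:osc} with exponent $q_0$. For \eqref{e:cz}, take $a=2q$ and $m=\theta r^{-2}$, with $\theta$ small in terms of $\epsilon$. For \eqref{e:rh}, take $a=nq$, $\theta=\theta(n,q)$ and $m=\bar f$, and note that $\bar f\le C(s/\zeta)^n\|\cQ\|_{1,B}$.
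\end{proof}

\section{The $\epsilon$-Regularity Theorem}\label{s:eps}

Fix $q>1$. Let $\fR_q$ be the class of noncollapsed limits \eqref{e:lim} for which the lower Ricci bounds tend to $0$ and $\int_{B_R(p_j)}|\Ric|^q\to0$ for every $R$. A diagonal argument gives the following. If $x_j\to x$ in a limit of manifolds satisfying \eqref{e:hyp}, and
\begin{equation}\label{e:tangent}
\lim_{r\to0}\limsup_{j\to\infty}r^2\|\Ric\|_{q,B_r(x_j)}=0,
\end{equation}
then every tangent cone at $x$ belongs to $\fR_q$. In particular, $\fR_q$ is closed under taking tangent cones.

\subsection{Smoothness of regular limits}
\begin{proposition}\label{p:smooth}
Let $\delta\le\delta(n,q)$. Suppose $(M_j,p_j)\to(X,p)$, the balls $B_1(p_j)$ are $\delta$-regular, and $\|\Ric\|_{q,B_1(p_j)}\to0$. Then a neighborhood of $p$ is a smooth Ricci flat manifold. Along a subsequence, the charts $u_j$ normalized on $B_1(p_j)$, and their inverses, converge uniformly near $p$ to a smooth chart and its inverse.
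\end{proposition}

\begin{proof}
For $y_j\to y\in B_{1/4}(p)$ and $s\le1/4$, put $N(s)=\limsup_j\|\cQ\|_{q,B_s(y_j)}$. By \eqref{e:cz}, $N(1/4)\le C$. Apply \eqref{e:rh} on $B_{\theta s}(y_j)$ and then Lemma \ref{l:osc} on $B_s(y_j)$. The Ricci terms vanish in the limit, so
\[
N(\theta s/2)\le C_2N(s),
\]
where $C_2=C_2(n,q)$ does not depend on $\theta$. Fix $\theta$ with $C_2\le(2/\theta)^{1/2}$, and then fix $\delta$. Iteration gives $N(s)\le Cs^{-1/2}$.

In the chart $u_j$, the function $f_j=\mathsf d(g_j,I)$ satisfies $|\nabla f_j|\le C\cQ^{1/2}$. Its average over $B_{1/4}(y_j)$ is bounded, by Lemma \ref{l:JN}. By the Poincar\'e inequality, its averages over $B_s(y_j)$ and $B_{s/2}(y_j)$ differ in the limit by at most $Cs^{3/4}$. So all these averages are bounded in the limit, independently of $y$ and $s$. By Lemma \ref{l:JN} again, the linear maps that normalize $u_j$ on $B_s(y_j)$, and their inverses, are bounded by a uniform constant for large $j$. The last inequality in Theorem \ref{t:chart} now shows that a subsequential limit $u$ of the $u_j$ is bi-Lipschitz on $B_{1/8}(p)$. It follows that $u_j^{-1}\to u^{-1}$ uniformly near $0$.

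Fix $1<q_1<q$. Near $0$ the $g_j$ are bounded in $W^{2,q_1}$ and the $\partial g_j$ in $L^{2q_1}$, while $g_j^{\pm1}$ are bounded in $L^t$ for a large $t$. Pass to a subsequential limit $g$. The compact Sobolev embedding and these bounds allow us to pass to the limit in \eqref{e:harm} and in the harmonic coordinate condition. By the preceding paragraph and \eqref{e:convert}, the averages of $|g|+|g^{-1}|$ over all small balls are bounded, and the average of $|\partial^2g|$ over a ball of radius $s$ is at most $Cs^{-1/2}$. Thus $g$ is uniformly elliptic, and $C^{1,1/2}$ by Morrey's lemma. By Schauder theory, $g$ is smooth and Ricci flat.

Finally we identify the distance. Limits of the functions $d_j(y_j,\cdot)$ have $g$-gradient at most $1$, by lower semicontinuity, so $d\le d_g$ locally. Conversely, let $\psi$ be smooth with $|\nabla\psi|_g\le1$. Then $\int(|\nabla\psi|_{g_j}-1)_+\,dv_{g_j}\to0$. By the segment inequality, $\psi$ is locally $1$-Lipschitz for $d$. Hence $d_g\le d$ locally.
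\end{proof}

By \eqref{e:rho}, a space in $\fR_q$ is smooth and Ricci flat near each point of density $1$. Also, a cone that is smooth at its vertex is $\dR^n$. So for $\delta\le\delta(n,q)$ we have a gap property:
\begin{equation}\label{e:gap}
\begin{gathered}
\text{if $Y\in\fR_q$ is a cone with vertex $x=\lim x_j$ and $Y\ne\dR^n$,}\\
\text{then $\rho_\delta(x_j)\to0$ and $\Theta(x)\le1-\delta/2$.}
\end{gathered}
\end{equation}
The second conclusion follows from the first. Indeed, if $\Theta(x)>1-\delta/2$, then every ball in $Y$ has volume ratio at least $\Theta(x)$, and $B_1(x_j)$ is $\delta$-regular for large $j$.

\subsection{Singularities of codimension $2$ and $3$}
\begin{theorem}\label{t:rigid}
Every $(n-3)$-symmetric cone in $\fR_q$ is isometric to $\dR^n$.
\end{theorem}

\begin{proof}
\emph{Codimension $2$.} By \cite{CC2}, an $(n-2)$-symmetric noncollapsed limit is $\dR^{n-2}\times C(S^1_\alpha)$, with a circle of length $\alpha\le2\pi$. Suppose that such a cone belongs to $\fR_q$ and that $\alpha<2\pi$. Let it be the limit of $(M_j,p_j)$, with $p$ on the axis. Fix $\delta<1-\alpha/2\pi$ for which Proposition \ref{p:smooth} holds.

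Choose splitting maps $u_j:B_2(p_j)\to\dR^{n-2}$, with $u_j(p_j)=0$ and errors tending to $0$, that converge to the projection. Let $\epsilon_j\to0$ sufficiently slowly, and let $G_j$ be given by Theorem \ref{t:slice} for $\epsilon_j$. Let $E_j$ be the set of $x\in B_1(p_j)$ such that $s^2\|\Ric\|_{q,B_s(x)}>\epsilon_j$ for some $s\le1/2$. By Vitali's lemma, $E_j$ is covered by balls of radii $5s_i$ with
\[
\sum s_i^{n-2}\le\sum s_i^{n-2q}\le C\epsilon_j^{-q}\int_{B_2(p_j)}|\Ric|^q\longrightarrow0 .
\]
Hence $|u_j(E_j)|\to0$. For fixed $t>0$, Theorem \ref{t:slice} applied on $B_t(p_j)$ gives $|u_j(B_t(p_j))|\ge ct^{n-2}$ for large $j$. So there are points $y_j\to p$ with $u_j(y_j)\in G_j\setminus u_j(E_j)$.

Let $\Sigma_j$ be the level set of $u_j$ through $y_j$, intersected with $\overline B_{1/2}(p_j)$. Let $x_j$ minimize $\rho$ on $\Sigma_j$. By \eqref{e:rho}, $\rho(x_j)\le\rho(y_j)\to0$, and $x_j\to p$. Rescale so that $\rho(x_j)=1$, and pass to a limit $(Y,x)$. This limit has Euclidean volume growth, and it belongs to $\fR_q$ because $x_j\notin E_j$.

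Apply the conclusion of Theorem \ref{t:slice} on $B_{R_j}(x_j)$ in the rescaled metric, with $R_j\to\infty$ slowly. We obtain maps $\pi_j=A_j(u_j-u_j(x_j))$ whose splitting errors tend to $0$ on every fixed ball. Along a subsequence they converge to the projection $\pi$ of a splitting $Y=\dR^{n-2}\times S$. On bounded sets, the zero set of $\pi_j$ is $\Sigma_j$.

Pass to a subsequence along which $\Sigma_j$ converges to a closed set $S'\subset\{0\}\times S$. It contains $x$. Since $\rho\ge1$ on $\Sigma_j$, Proposition \ref{p:smooth} applies at every point of $S'$. In the charts which it provides, $\pi_j$ converges uniformly to the smooth submersion $\pi$. By degree theory on transversal discs, every nearby zero of $\pi$ is a limit of zeros of $\pi_j$. Hence $S'$ is also open in $\{0\}\times S$, and so equals it.

Therefore $Y$ is smooth and Ricci flat. Since $S$ is a surface, $Y$ is flat, and Euclidean volume growth gives $Y=\dR^n$. Volume convergence then implies $\rho(x_j)\to\infty$, a contradiction.

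\emph{Codimension $3$.} Let $Y=\dR^{n-3}\times C(Z)\in\fR_q$. Tangent cones at points off the axis are $(n-2)$-symmetric, hence Euclidean. So $Y$ is smooth and Ricci flat off the axis, and $Z$ is a closed surface of curvature $1$. Bru\`e, Pigati and Semola \cite[Theorem 1.6]{BPS} proved that $\dR^{n-3}\times C(\mathbb{RP}^2)$ is not a noncollapsed limit of manifolds with a lower Ricci bound. Thus $Z=S^2$.
\end{proof}

\begin{theorem}\label{t:eps}
For $q>1$ and $0<\delta\le1/10$ there is $\eta(n,\rv,q,\delta)>0$ with the following property. Suppose $\Ric\ge-(n-1)\eta$, $\Vol(B_1(p))\ge\rv$, $\|\Ric\|_{q,B_2(p)}\le\eta$, and $B_2(p)$ is $(n-3,\eta)$-symmetric. Then $\rho_\delta\ge\delta/2$ on $B_1(p)$.
\end{theorem}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$. The balls $B_2(p_j)$ subconverge to a ball centered on the axis of an $(n-3)$-symmetric cone. This cone is the tangent cone of the limit at $p$, so it belongs to $\fR_q$ by \eqref{e:tangent}. By Theorem \ref{t:rigid} it is $\dR^n$. Volume convergence and the Bishop--Gromov inequality give a contradiction.
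\end{proof}

\section{Estimates on Neck Regions}\label{s:neck}

\subsection{A homogeneous estimate}
The term $\epsilon s^{-2}$ in \eqref{e:cz} is too crude for the $L^2$ estimate. We replace it by the following quantity.

\begin{definition}
Fix $L\ge1$ and $\delta>0$, and let $B=B_s(y)$. A smooth map $F:B\to\dR^{n-3}$ is \emph{admissible} if $|\nabla F_a|\le L$ for each component and, for each unit vector $\xi$, the oscillation of $\xi\cdot F$ on $\frac1{10}B$ is at least $s/L$. Define
\[
\beta(B)^2=\min\Big\{1,\ \inf\, s^2\fint_B\sum_a|\nabla^2F_a-\lambda g|^2\Big\},
\]
where the infimum is over admissible $F$ and constants $\lambda$ with $s|\lambda|\le2\delta$.
\end{definition}

\begin{lemma}\label{l:hom}
There is $C_1(n)$ with the following property. Let $0<\theta<1/10$ and $\delta\le\delta(n,L,\theta)$. For every $\delta$-regular ball $B=B_s(y)$ there is a constant $c$ with $0\le c\le Cs^{-2}\beta(B)$ and
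\[
\fint_{\theta B}\big||\Rm|-c\big|\le C_1\theta\|\Rm\|_{7/4,B}+C\|\Ric\|_{7/4,B},
\]
where $C=C(n,L,\theta)$.
\end{lemma}

\begin{proof}
Rescale so that $s=2$, and let $\epsilon>0$ be small. By \eqref{e:cz},
\[
\|\cQ\|_{7/4,\frac12B}\le C_\epsilon\|\Ric\|_{7/4,B}+\epsilon .
\]
If the first term on the right is at least $\epsilon$, the lemma holds with $c=0$. So assume $\|\cQ\|_{7/4,\frac12B}\le2\epsilon$. In this proof $o(1)$ refers to $\epsilon\to0$ with $\delta\le\delta(\epsilon)$. Put
\[
N=\|\Rm\|_{7/4,B},\qquad \mathcal R=o(1)N+C\|\Ric\|_{7/4,B}.
\]

Use the chart normalized on $\frac12B$, with $D$ and $\chi$ as before. Let $W=(R_{ijkl})$, let $T_{jl}=\sum_kW_{kjkl}$, and let $\Gamma$ denote the Christoffel symbols. By \eqref{e:convert}, $\|W\|_{L^{5/3}(D)}\le CN$ and $\|\Gamma\|_{L^3(D)}=o(1)$. Also $T=\pm\Ric+(I-g^{-1})*W$. With $b=15/14$ it follows that
\[
\|T\|_{L^b(D)}+\|\Gamma*W\|_{L^b(D)}\le\mathcal R .
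\]
The second Bianchi identity and its Euclidean contraction read
\begin{align*}
\partial_mW_{ijkl}+\partial_iW_{jmkl}+\partial_jW_{mikl}&=\Gamma*W,\\
\sum_k\partial_kW_{ijkl}-\partial_iT_{jl}+\partial_jT_{il}&=\Gamma*W .
\end{align*}
Apply $\partial_m$ to the first equation, sum over $m$, and use the second together with the symmetries of $W$. This gives $\Delta_0W=\partial^2*T+\partial*(\Gamma*W)$. By the Euclidean Calder\'on--Zygmund inequality, there is a harmonic $H$ on $D$ with $\|W-H\|_{L^b(D)}\le C\mathcal R$. Put $\overline W=\int\chi W$. As in the proof of Lemma \ref{l:osc},
\begin{equation}\label{e:oscRm}
\fint_{\theta B}\big||\Rm|-|\overline W|\big|\le C(n)\theta N+C\theta^{-n}\mathcal R .
\end{equation}

We claim that
\begin{equation}\label{e:mean}
|\overline W|\le C\beta(B)+C\mathcal R .
\end{equation}
Since $|\overline W|\le C\epsilon$, we may assume $\beta(B)<\epsilon$. Let $\beta(B)<\beta'<\epsilon$. Choose $F$ and $\lambda$ as in the definition of $\beta$, such that $S_a=\nabla^2F_a-\lambda g$ satisfies $\|S_a\|_{2,B}\le\beta'$. Fix $t>n$. The derivatives $\partial F_a$ are bounded in $L^{2t}(D)$, and
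\[
\partial^2F_a=S_a+\lambda g+\Gamma*\partial F_a=o(1)\quad\text{in }L^1(D).
\]
By the Poincar\'e inequality and interpolation, there are constant vectors $e_a$, with $|e_a|\le CL$, such that $\partial F_a-e_a$ and $\nabla F_a-e_a$ are $o(1)$ in $L^t(D)$. By Morrey's inequality, $F_a-e_a\cdot x$ has oscillation $o(1)$ on $D$. Admissibility therefore gives $|\sum\xi_ae_a|\ge(CL)^{-1}$ for every unit vector $\xi$.

The Ricci identity says that $\nabla_iS_{a,jk}-\nabla_jS_{a,ik}=\pm W_{ijkl}\nabla^lF_a$. Multiply by $\chi$ and integrate by parts with respect to $dx$. This yields
\[
|\overline W(\cdot,\cdot,\cdot,e_a)|\le C\int_D(1+|\Gamma|)|S_a|\,dx+o(1)N\le C\beta'+o(1)N .
\]
The trace of $\overline W$ is at most $C\mathcal R$. An algebraic curvature tensor that is annihilated by $n-3$ independent vectors is a curvature tensor on their $3$-dimensional orthogonal complement, where it is determined by its trace. Hence
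\[
|\overline W|\le C(n,L)\Big(\sum_a|\overline W(\cdot,\cdot,\cdot,e_a)|+|{\rm tr}\,\overline W|\Big),
\]
and \eqref{e:mean} follows. Take $c=\min\{|\overline W|,C\beta(B)\}$. For small $\epsilon$ and $\delta$, the lemma follows from \eqref{e:oscRm} and \eqref{e:mean}.
\end{proof}

\subsection{The entropy estimate}
Write the heat kernel with pole $z$ as $K=(4\pi t)^{-n/2}e^{-f}$, and put
\[
\phi_{z,t}=2tf,\qquad \cE(z,t)=\fint_{B_{4\sqrt t}(z)}|\nabla^2\phi_{z,t}-g|^2 .
\]

\begin{lemma}\label{l:ent}
If $\Ric\ge-(n-1)$ and $\Vol(B_1(z))\ge\rv$, then $|\nabla\phi_{z,t}|\le C(n,\rv)\sqrt t$ on $B_{4\sqrt t}(z)$ for $t\le1$, and
\[
\int_0^1\cE(z,t)\,\frac{dt}t\le C(n,\rv).
\]
\end{lemma}

\begin{proof}
On $B_8(z)\times(0,1]$, with $d=d(z,\cdot)$, the standard estimates \cite{LY,SC} give
\begin{gather*}
|f|\le C(1+d^2/t),\qquad K+t|\partial_tK|\le Ct^{-n/2}e^{-d^2/5t},\\
|\nabla f|^2K\le2\partial_tK+CK/t .
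\end{gather*}
These imply the gradient bound, and that $K\ge ct^{-n/2}$ on $B_{4\sqrt t}(z)$. Let $w=t(2\Delta f-|\nabla f|^2)+f-n$. Since $K\Delta f=K|\nabla f|^2-\partial_tK$, they also imply
\[
\int_{B_8(z)}(|w|+t|\nabla f|^2)K\le C\qquad\text{for all }t\le1 .
\]
Ni's entropy identity \cite{Ni} is
\[
(\partial_t-\Delta)(wK)=-2t\Big(\Big|\nabla^2f-\frac g{2t}\Big|^2+\Ric(\nabla f,\nabla f)\Big)K .
\]
Multiply it by a cutoff function that equals $1$ on $B_4(z)$, is supported in $B_8(z)$, and has bounded Laplacian. Integrate over $M\times[t_0,1]$, and let $t_0\to0$.
\end{proof}

\subsection{Summation over the scales}
Write $\beta(y)=\beta(B_{\rho(y)}(y))$, with $\rho^{-4}\beta^2=0$ if $\rho=\infty$. We only need measurable majorants of $\beta$, so integrals involving it are understood as upper integrals.

\begin{proposition}\label{p:local}
There is $L=L(n,\rv)$ with the following property. For $q_0>1$ and $\delta\le\delta(n,q_0)$ there are $\sigma,C>0$, depending on $n,\rv,q_0,\delta$, as follows. Suppose $\Ric\ge-(n-1)\sigma^2$, and $\Vol(B_s(x))>\rv s^n$ for $x\in B_5(p)$ and $s\le1$. Put
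\[
\cG=\{y\in B_1(p):\ s^2\|\Ric\|_{q_0,B_s(y)}\le\sigma\ \text{ for all }s\le1/\sigma\}.
\]
Then
\[
\Vol(\cG\cap\{\rho<r\})\le Cr^4\quad\text{for all }r>0,\qquad \int_{\cG}\rho^{-4}\beta^2\le C .
\]
\end{proposition}

\begin{proof}
Let $2\eta$ be the constant of Theorem \ref{t:eps} for the exponent $q_0$, and take $\sigma$ much smaller than $\eta$. If $y\in\cG$ and $B_s(y)$ is $(n-3,\eta)$-symmetric with $s<1$, then $\rho(y)\ge\delta s/4$. So the first estimate follows from Theorem \ref{t:strat}.

For the second, apply Theorem \ref{t:neck} with $k=n-4$. If $B_{r_b}(x_b)$ meets $\cG$, then Theorem \ref{t:eps} gives $\rho\ge\delta r_b/2$ on this ball. Its contribution is at most $Cr_b^k$. It remains to show that each neck region $\cN\subset B_{2r}(x_*)$ satisfies
\begin{equation}\label{e:neckgoal}
\int_{\cG\cap\cN\cap B_r(x_*)}\rho^{-4}\beta^2\le Cr^k .
\end{equation}

Let $y$ lie in this domain of integration, and put $d=d(y,\cC)$. If $d\le r/100$, let $x\in\cC$ be nearest to $y$ and put $\ell=4d$. Otherwise put $x=x_*$ and $\ell=r$. In both cases $r_x\le\ell$, $y\in B_\ell(x)$, $\ell\le100d$, and (n4) applies to $B_\ell(x)$. In the first case, use (n4) to choose $x^0=x,x^1,\dots,x^k\in\cC$ within $\tau\ell$ of the points of $\cL_{x,\ell}$ corresponding to $0$ and to $d$ times the standard basis vectors of $\dR^k$.

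\medskip
\noindent{\bf Claim.} There is $c>0$ such that, for small $\sigma$, we have $\rho(y)\ge cd$. If $d\le r/100$, then also $\rho(y)\le2\delta d$, and the map
\[
F=d^{-1}(\phi_{z_0,t},\dots,\phi_{z_k,t})
\]
is admissible on $B_{\rho(y)}(y)$ for all $t\in[d^2,2d^2]$ and all $z_a\in\cC\cap B_{d/100n}(x^a)$.

\medskip
Take any sequence of such configurations with $\sigma\to0$, rescale so that $d=1$, and pass to a limit $Y$. Since the points $y$ lie in $\cG$, we have $Y\in\fR_{q_0}$. By (n2) and (n5), $Y$ is a cone with vertex $x$, and also with vertex at each limit $z_a$. By (n3), $Y=\dR^k\times C(Z)$, and $Y$ is not $(k+1)$-symmetric. By cone splitting, the $z_a$ lie on the axis. By (n4), the limit point $y$ has distance at least $1/2$ from the axis.

The tangent cones at $y$ are thus $(n-3)$-symmetric, and so are Euclidean by Theorem \ref{t:rigid}. By \eqref{e:rho}, $\rho(y)$ stays bounded away from $0$ along the sequence. By \eqref{e:gap}, $\rho(x)\to0$. Since $\rho$ is $\delta$-Lipschitz, in the first case we eventually have $\rho(y)\le2\delta$.

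The gradient bound for $F$ is in Lemma \ref{l:ent}. Heat kernels converge locally uniformly, and the heat kernel of a cone with pole at a vertex is a multiple of the Gaussian \cite{Di}. Hence $F_a$ converges to $\frac12d(z_a,\cdot)^2$ plus a constant. Consider the flat half-space $\dR^k\times[0,\infty)\subset Y$ through $y=(y',y'')$. In it, the gradients of these limits at $y$ are $(y'-z_a,y'')$, for $0\le a\le k$. Here $1/2\le y''\le1$ and $|y'|\le1$, and the $z_a$ are within $1/50n$ of the vertices of the standard simplex. So these vectors form a basis of $\dR^{k+1}=\dR^{n-3}$ whose inverse matrix is bounded by $C(n)$. For $s\le2\delta$ and unit $\xi$, the limit of $\xi\cdot F$ therefore has oscillation at least $c(n)s$ on $B_{s/10}(y)$. As $\rho(y)$ stays bounded away from $0$, the map $F$ is eventually admissible, for a suitable $L(n,\rv)$. This proves the claim.

\medskip
The points with $d>r/100$ contribute at most $Cr^k$ to \eqref{e:neckgoal}. For the other points, use $F$ and $\lambda=1/d$ in the definition of $\beta$. Since $\rho(y)\ge cd$, we get $\beta(y)^2\le C\sum_a\cE(z_a,t)$. Moreover $\mu(B_{d/100n}(x^a))\ge c(n)d^k$. This follows from Theorem \ref{t:neck} if $r_{x^a}\le d/100n$, and from the atom at $x^a$ otherwise. Averaging over $t$ and the $z_a$ gives
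\[
\rho(y)^{-4}\beta(y)^2\le Cd^{-n}\int_{\cC\cap B_{3d}(y)}\int_{d^2}^{2d^2}\cE(z,t)\,\frac{dt}t\,d\mu(z).
\]
Integrate in $y$. For fixed $(z,t)$, the points $y$ that occur lie in $B_{3\sqrt t}(z)$ and have $d\ge\sqrt{t/2}$. By Fubini's theorem and Lemma \ref{l:ent}, the total is at most
\[
C\int_{B_{1.1r}(x_*)}\int_0^1\cE(z,t)\,\frac{dt}t\,d\mu(z)\le C\mu(B_{1.1r}(x_*)).
\]
If there is any point with $d\le r/100$, then (n5) gives $r_z\le r/10$ for all $z\in\cC$. Cover $\cC\cap B_{1.1r}(x_*)$ by $C(n)$ balls of radius $r/10$ centered on $\cC$. Theorem \ref{t:neck} then gives $\mu(B_{1.1r}(x_*))\le Cr^k$. This proves \eqref{e:neckgoal}.
\end{proof}

\section{Effective Estimates and Proofs of the Main Theorems}\label{s:proofs}

In this section $1<q\le2$ and $q_0=(1+q)/2$. By \eqref{e:hyp}, $\Vol(B_s(x))>c(n)\rv s^n$ for $x\in B_3(p)$ and $s\le1$. We take $L$ from Proposition \ref{p:local} for this noncollapsing constant, and put
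\[
J=1+\int_{B_2(p)}|\Ric|^q .
\]

\subsection{Estimates on the regular radius}
\begin{proposition}\label{p:global}
Assume \eqref{e:hyp} and $\delta\le\delta(n,q)$. With $C=C(n,\rv,q,\delta)$,
\begin{equation}\label{e:weak}
\Vol(B_{3/2}(p)\cap\{\rho<r\})\le CJr^{2q}\qquad\text{for all }r>0,
\end{equation}
and
\begin{equation}\label{e:strong}
\int_{B_{3/2}(p)}\rho^{-2q}\le CJ\ \ \text{ if }q<2,\qquad \int_{B_{3/2}(p)}\rho^{-4}\beta^2\le CJ\ \ \text{ if }q=2 .
\end{equation}
\end{proposition}

\begin{proof}
Take $\sigma<1/10$ from Proposition \ref{p:local}. For $x\in B_{3/2}(p)$, let $s(x)>0$ be the largest $s\le1/10$ such that $t^2\|\Ric\|_{q_0,B_t(x)}\le\sigma$ for all $t\le s$. The sets
\[
E_j=\{2^{-j}\le s(x)<2^{-j+1}\},\qquad j\ge4,
\]
partition $B_{3/2}(p)$. Put $r_j=\sigma2^{-j}$. Cover $E_j$ by balls $B_{ji}$ of radius $r_j$, centered in $E_j$, such that the balls $\frac12B_{ji}$ are disjoint for fixed $j$. Let $N_j$ be their number. Then $N_4\le C$.

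For $j\ge5$, equality holds at the scale $s(x)$ for every $x\in E_j$. So the function $\cM(y)=\sup_{s\le1/4}\|\Ric\|_{q_0,B_s(y)}$ is at least $c4^j$ on each $\frac12B_{ji}$. Since $q>q_0$, the maximal theorem gives
\begin{equation}\label{e:sum}
\sum_jN_jr_j^{n-2q}\le C+C\sum_{j\ge5}4^{jq}\,\Vol\big(B_{7/4}(p)\cap\{\cM\ge c4^j\}\big)\le CJ .
\end{equation}

When $B_{ji}$ is rescaled to unit radius, Proposition \ref{p:local} applies and $E_j\cap B_{ji}\subset\cG$. Hence
\[
\Vol(E_j\cap B_{ji}\cap\{\rho<r\})\le Cr_j^n\min\{1,(r/r_j)^4\},\qquad \int_{E_j\cap B_{ji}}\rho^{-4}\beta^2\le Cr_j^{n-4}.
\]
The first bound is at most $Cr_j^{n-2q}r^{2q}$. For $q<2$ it also gives $\int_{E_j\cap B_{ji}}\rho^{-2q}\le Cr_j^{n-2q}$. Now sum, using \eqref{e:sum}.
\end{proof}

\subsection{Proof of Theorem \ref{t:curv}}
First let $q<2$. Fix $\delta$ so that Propositions \ref{p:cz} and \ref{p:global} hold, with $\epsilon=1$ in the former. Put $r=\min\{\rho,1/10\}$. By \eqref{e:cz},
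\[
\fint_{B_{r(x)/2}(x)}|\Rm|^q\le C\fint_{B_{r(x)}(x)}|\Ric|^q+Cr(x)^{-2q}.
\]
Integrate over $x\in B_{3/2}(p)$. Since $r$ is $\frac1{10}$-Lipschitz, Fubini's theorem and \eqref{e:strong} give $\int_{B_1(p)}|\Rm|^q\le CJ$.

Now let $q=2$. Take $\eta$ from Lemma \ref{l:real}, for the exponents $7/4<2$ and $a=4$. Fix $\theta$ with $C_1\theta\le\eta$. Then fix $\delta$ so that Lemma \ref{l:hom} and Proposition \ref{p:global} hold. Let $\Omega=B_{3/2}(p)$ and $r=\min\{\rho,\zeta/10\}$. By Lemma \ref{l:hom}, the hypothesis of Lemma \ref{l:real} holds for $f=|\Rm|$ and $h=C|\Ric|$, with
\[
c(x,r(x))\le C\rho(x)^{-2}\beta(x)+C\zeta(x)^{-2}.
\]
Therefore, by \eqref{e:strong},
\[
\int_\Omega|\Rm|^2\zeta^4\le C\int_\Omega\big(|\Ric|^2+\rho^{-4}\beta^2+1\big)\le CJ .
\]
Since $\zeta\ge1/2$ on $B_1(p)$, the theorem follows. \qed

\subsection{Proof of Theorems \ref{t:main} and \ref{t:q}}
Given $\epsilon$, fix $\delta<\epsilon$ as in Proposition \ref{p:global}. By \eqref{e:rho}, $\rho(x_j)\to0$ whenever $x_j\to x\in\cS_\epsilon$. Since $\rho$ is $\delta$-Lipschitz, points of $M_j$ approximating $T_r(\cS_\epsilon\cap B_1(p))$ eventually lie in $B_{3/2}(p_j)\cap\{\rho<r\}$. The tube estimates in both theorems now follow from \eqref{e:weak} and volume convergence. For $q=2$, a packing argument turns the tube estimate into
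\begin{equation}\label{e:finite}
\cH^{n-4}(\cS_\epsilon\cap B_1(p))\le C(n,\rv,\epsilon)(1+\Lambda).
\end{equation}

To treat all of $\cS$, pass to a subsequence along which the measures $|\Ric|^{q_0}dv_{g_j}$ converge weakly on $B_2(p)$. By H\"older's inequality and volume convergence, the limit is $f\,d\cH^n$ with $f\in L^{q/q_0}$. As $f^{q/q_0}$ is integrable, the standard Vitali argument shows that
\[
E=\Big\{x\in B_1(p):\ \limsup_{r\to0}r^{2q-n}\int_{B_r(x)}f^{q/q_0}>0\Big\}
\]
has $\cH^{n-2q}(E)=0$. At every $x\in B_1(p)\setminus E$, H\"older's inequality gives \eqref{e:tangent} with exponent $q_0$. So all tangent cones at such points belong to $\fR_{q_0}$. By Theorem \ref{t:rigid} and \eqref{e:gap}, there is $\epsilon_0(n,q)>0$ with
\[
(\cS\cap B_1(p))\setminus E\subset\cS^{n-4}\cap\cS_{\epsilon_0}.
\]

If $q<2$, then $\dim\cS^{n-4}<n-2q$, and Theorem \ref{t:q} follows. If $q=2$, the measure bound follows from \eqref{e:finite}, and rectifiability from Theorem \ref{t:strat}. The latter also shows that at almost every singular point every tangent cone is $\dR^{n-4}\times C(Z)$, and this cone lies in $\fR_{q_0}$. By Theorem \ref{t:rigid} and Proposition \ref{p:smooth}, it is smooth and Ricci flat off the axis. Thus $Z$ is an Einstein $3$-manifold of curvature $1$, that is, $Z=S^3/\Gamma$. \qed

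\subsection{Proof of Corollary \ref{c:four}}
By volume comparison, $M$ is covered by at most $C(D)$ unit balls, each of volume at least $c(D)\rv$. Theorem \ref{t:curv} gives $\int_M|\Rm|^2\le C(\rv,D)(1+\Lambda)$. By \cite[Theorem 1.1]{JW}, closed $n$-manifolds with $\Ric\ge-(n-1)$, volume bounded below, and diameter and $\int|\Rm|^{n/2}$ bounded above have a bounded number of diffeomorphism types. \qed

\section{Open Questions}\label{s:open}

Our proofs use $q>1$ both in the Calder\'on--Zygmund inequality and in the maximal theorem. The case $q=1$ is related to Naber's conjecture \cite{Na} that \eqref{e:hyp} alone bounds $\int_{B_1(p)}|\Scal|$.

\begin{question}
Do Theorems \ref{t:curv} and \ref{t:eps} hold for $q=1$?
\end{question}

Example \ref{ex} shows that $q=2$ is the threshold for codimension $4$. It does not show that the dimension bound $n-2q$ of Theorem \ref{t:q} is attained.

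\begin{question}
For $1<q<2$, what is the largest possible dimension of $\cS$ when the scalar curvatures are bounded in $L^q$?
\end{question}

\end{document}
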